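\documentclass[10pt]{article}

\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{E}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\val}{\mathrm{val}^*}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}{\langle}
\newcommand{\ke}{\rangle}
\newcommand{\proof}{\noindent\textit{Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Tsirelson's Theorem with Marginals\\ and the Threshold of Undecidability}
\author{Claude}
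\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Tsirelson's description of two-valued quantum correlations by Gram matrices fails once the expectations of the single observables are recorded as well. The loss is determined exactly. It is a factor $3/2$ for two parties, $\sqrt2$ if the marginals of only one party are kept, and $1+1/\sqrt2$ for symmetries in a tracial algebra. The last number is proved to be a sharp computational threshold: linear functionals of the first and second moments can be maximised in polynomial time within any larger factor, and by no algorithm at all within any smaller one. It is also the exact factor by which Connes' embedding conjecture fails for such moments. For two parties, approximation is shown to be impossible below $4/3$. For the bias of tilted XOR games the threshold is placed between $5/4$ and $\sqrt2$, where the previous bounds were about $1+4\cdot10^{-8}$ and $1.78$.
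\end{abstract}

\section{Introduction}

A basic question about quantum correlations is which arrays of numbers can occur as the expectations of products of observables. For two parties with outcomes $\pm1$ it was answered by B.~Tsirelson \cite{Ts}: the possible arrays are
\begin{equation}\label{eq.tsirelson}
\br\psi,A_x\otimes B_y\,\psi\ke=\br u_x,v_y\ke
\end{equation}
with $u_x,v_y$ arbitrary unit vectors in a real Hilbert space. In consequence the quantum value of an XOR game is given by a semidefinite programme \cite{CHTW}, and so is the value of the non-commutative maximum cut problem \cite{CMS}.

The products (\ref{eq.tsirelson}) do not determine the distribution of the outcomes, for which one also needs the marginals $\br\psi,A_x\otimes\one\,\psi\ke$ and $\br\psi,\one\otimes B_y\,\psi\ke$. With these the picture changes completely. T.~Russell \cite{Ru} showed that Connes' embedding problem is equivalent to a statement about two-outcome correlations with marginals, a statement which is false by \cite{JNVWY}. Recently R.~Cleve, E.~Culf and A.~Taller \cite{CCT} studied ``tilted XOR games'', in which the marginals of one player enter. They proved that the halting problem reduces to approximating the quantum value within about $10^{-8}$, and deduced a similar result for the non-commutative maximum cut with one variable fixed to $\one$. On the side of algorithms there is a bound of S.~Beigi for general binary games \cite{Be}. For tilted XOR games the guarantees listed in \cite{CCT} are those of classical rounding, which approximates the bias within the bound $1.782\ldots$ on Grothendieck's constant. The complexity in the wide range between the two results is posed there as an open question.

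We study this question for multiplicative approximation. In Section \ref{sec.rounding} we adjoin to (\ref{eq.tsirelson}) a unit vector $\Omega$ which stands for the identity, and find by how much such ``vector correlations'' must be shrunk in order to become quantum. The answers are
\begin{equation}
\sqrt2,\qquad \frac32,\qquad 1+\frac1{\sqrt2}
\end{equation}
respectively for the marginals of one party, for those of both, and for the moments $\tau(Y_k)$, $\tau(Y_kY_l)$ of symmetries in a tracial algebra. The first two are smaller than Grothendieck's constant and so are out of reach of classical strategies.

The next two sections contain the analysis needed for the converse. In Section \ref{sec.radius} we prove a sharp trace inequality for operators of numerical radius one. In Section \ref{sec.limit} we show that such operators arise as limits of random sums with small matrix coefficients, because the limit does not remember the bias of the random signs.

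Section \ref{sec.subspace} turns the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of \cite{JNVWY} into a statement about linear subspaces: one cannot tell a subspace which contains a family of projective measurements from one which is almost orthogonal to all families of measurements. The encoding of a game in a subspace comes from the classical reductions of \cite{GRSW,BRS}, and the padding which we use is due to S.~Khot \cite{Kh} (see \cite{MS} for its quantum version).

In Section \ref{sec.threshold} we obtain the main theorem. In the tracial case it settles the problem: every factor above $1+1/\sqrt2$ can be achieved in polynomial time, and no factor below it can be achieved by any algorithm. The same number measures the distance between the moments coming from matrices and those coming from arbitrary tracial von Neumann algebras. For two parties we do not find the exact threshold. We show that it lies in $[4/3,3/2]$, and in $[5/4,\sqrt2]$ if only one marginal is used.

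The last section applies the results to tilted XOR games. There we also show that a semidefinite programme determines their quantum value up to squaring.

\section{Definitions and rounding of vector correlations}\label{sec.rounding}

By an \textit{observable} we mean a selfadjoint contraction, and by a \textit{symmetry} a selfadjoint unitary. A \textit{tracial algebra} is a von Neumann algebra with a faithful normal tracial state $\tau$. The operator norm is written $\|\cdot\|_\infty$, and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices.

\begin{definition}{\rm
Let $x$ and $y$ run over two finite sets. A \textit{correlation} is a real array $(a_x,b_y,c_{xy})$. It belongs to $\Q^c$ if
\begin{equation}
a_x=\br\psi,A_x\psi\ke,\qquad b_y=\br\psi,B_y\psi\ke,\qquad c_{xy}=\br\psi,A_xB_y\psi\ke
\end{equation}
for a unit vector $\psi$ and observables with $A_xB_y=B_yA_x$. It belongs to $\Q$ if moreover the $A_x$ and the $B_y$ act on the two factors of a tensor product of finite dimensional spaces. It belongs to $\V$ if
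\begin{equation}
a_x=\br\Omega,u_x\ke,\qquad b_y=\br\Omega,v_y\ke,\qquad c_{xy}=\br u_x,v_y\ke
\end{equation}
for unit vectors $\Omega,u_x,v_y$ in a real Hilbert space.}
\end{definition}

\begin{definition}{\rm
The set $\D^c_n$ consists of the arrays
\begin{equation}
a_k=\tau(Y_k)\quad(1\le k\le n),\qquad c_{kl}=\tau(Y_kY_l)\quad(1\le k<l\le n)
\end{equation}
where $Y_1,\dots,Y_n$ are symmetries in a tracial algebra. Its subset $\D_n$ is obtained from finite dimensional algebras. The set $\V_n$ consists of the arrays $a_k=\br\Omega,u_k\ke$, $c_{kl}=\br u_k,u_l\ke$ with real unit vectors $\Omega,u_1,\dots,u_n$.}
\end{definition}

\begin{definition}{\rm
A \textit{Bell functional} is a real linear form $\Phi$ in the variables $(a_x,b_y,c_{xy})$. It is \textit{one-sided} if it does not involve the $a_x$. A \textit{tracial functional} is a real linear form in $(a_k,c_{kl})$. The supremum of $\Phi$ over a set $\mathcal{C}$ is denoted by $\Phi[\mathcal{C}]$.}
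\end{definition}

\noindent
\textbf{Remarks.} 1) All these sets are convex and contain $0$. In a game with binary answers, the advantage of a strategy over uniformly random answers is a Bell functional.

\noindent
2) The sets $\D_n$ and $\D_n^c$ are unchanged if the $Y_k$ are allowed to be observables. Indeed, for independent $t_k$ uniform in $[-1,1]$ the symmetry $\mathrm{sign}(Y_k-t_k)$ has mean $Y_k$, and in finite dimension it takes finitely many values.

\noindent
3) We have $\Q\subset\Q^c\subset\V$. Take $\Omega=\psi$, $u_x=A_x\psi$, $v_y=B_y\psi$ with the real part of the inner product, and bring the vectors to length one by adding mutually orthogonal components. In the same way $\D_n\subset\D_n^c\subset\V_n$.

\noindent
4) The numbers $\Phi[\V]$ and $\Phi[\V_n]$ are values of semidefinite programmes, and they are at least the modulus of any coefficient of $\Phi$. For rational $\Phi$ they can therefore be computed to any fixed relative precision in polynomial time.

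\medskip

As in \cite{Ts} we shall use a Clifford system. This is a linear map $\gamma$ from a finite dimensional real Hilbert space to traceless selfadjoint matrices such that $\gamma(u)^2=\|u\|^2\one$. The normalised trace of $\gamma(u)\gamma(v)$ is $\br u,v\ke$, and so is the expectation of $\gamma(u)\otimes\gamma(v)^T$ in the maximally entangled state.

\begin{theorem}\label{th.rounding}
1) We have $\frac23\V\subset\Q$, and the constant cannot be increased.

\noindent
2) One-sided Bell functionals satisfy $\Phi[\V]\le\sqrt2\,\Phi[\Q]$, and the constant cannot be decreased.

\noindent
3) We have $(2-\sqrt2)\,\V_n\subset\D_n$ for all $n$.
\end{theorem}

\proof
Given a point of $\V$, write $u_x=a_x\Omega+u'_x$ and $v_y=b_y\Omega+v'_y$. The operators
\begin{equation}
A_x=a_x\,\sigma_3\otimes\one+\sigma_1\otimes\gamma(u'_x),\qquad
B_y=b_y\,\sigma_3\otimes\one+\sigma_1\otimes\gamma(v'_y)^T
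\end{equation}
are symmetries. We put the two Clifford factors in the maximally entangled state and the two copies of $\C^2$ in a state $\varphi$. Let $(m_1,m_2,m_3,m_4)$ be the values of $\varphi$ on $\sigma_3\otimes\one$, $\one\otimes\sigma_3$, $\sigma_3\otimes\sigma_3$, $\sigma_1\otimes\sigma_1$. As $\gamma$ is traceless, the resulting correlation is
\begin{equation}\label{eq.rounded}
\big(m_1a_x,\ m_2b_y,\ m_3a_xb_y+m_4\br u'_x,v'_y\ke\big).
\end{equation}

\noindent
1. The vectors $(3|00\ke+|11\ke)/\sqrt{10}$ and $(|01\ke+|10\ke)/\sqrt2$ give the quadruples $(\frac45,\frac45,1,\frac35)$ and $(0,0,-1,1)$. Their mixture with weights $\frac56$ and $\frac16$ has all $m_j=\frac23$, and then (\ref{eq.rounded}) is $\frac23(a_x,b_y,c_{xy})$. For the optimality take $\Phi=a_1+b_1-c_{11}$. From $(\one-A_1)(\one-B_1)\ge0$ we get $\Phi[\Q^c]\le1$. Two vectors at $60^\circ$ on either side of $\Omega$ give $\frac32$.

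\noindent
2. Start from $\cos\frac\pi8|00\ke+\sin\frac\pi8|11\ke$ and apply $\sigma_1\otimes\one$ with probability $\frac12(1-1/\sqrt2)$. This gives $m_2=m_3=m_4=1/\sqrt2$. For the optimality take $\Phi=b_1+b_2+c_{11}-c_{12}$. It is the expectation of $(\one+A_1)B_1+(\one-A_1)B_2$, so $\Phi[\Q^c]\le2$. The vectors $u_1\perp\Omega$ and $v_{1,2}=(\Omega\pm u_1)/\sqrt2$ give $2\sqrt2$.

\noindent
3. Write $u_k=a_k\Omega+u'_k$. The operators $(a_k\one+\gamma(u'_k))/\sqrt2$ are observables because $|a_k|+\|u_k'\|\le\sqrt2$. They produce the array $(a_k/\sqrt2,\ c_{kl}/2)$. The symmetries $\gamma(u_k)$ produce $(0,c_{kl})$. Mixing the two with weights $2\sqrt2-2$ and $3-2\sqrt2$ we get $(2-\sqrt2)(a_k,c_{kl})$.
\qed

\noindent
Note that $(2-\sqrt2)^{-1}=1+1/\sqrt2$. The optimality of this third constant is contained in Corollary \ref{cor.connes}.

\section{Operators of numerical radius one}\label{sec.radius}

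Both constructions in the last step have the form $Y_k=a_kD+\|u'_k\|L_k$, where $D+iL_k$ has numerical radius at most one. We now prove an inequality for all such pairs, which becomes an equality for these two.

We need the following theorem of T.~Ando \cite{An}. A bounded operator $T$ has numerical radius at most one if and only if there is a selfadjoint $Z$ with
\begin{equation}\label{eq.ando}
\left(\begin{array}{cc}\one+Z&T\\T^*&\one-Z\end{array}\right)\ge0,
\end{equation}
and in that case there is a largest such $Z$. The largest solution commutes with every unitary which commutes with $T$. Hence it lies in the von Neumann algebra generated by $T$.

\begin{proposition}\label{prop.radius}
Let $D,L$ be selfadjoint elements of a tracial algebra such that $\|\cos\theta\,D+\sin\theta\,L\|_\infty\le1$ for all $\theta$. Then
\begin{equation}\label{eq.radius}
2\sqrt2\,\tau(D)+\tau(D^2)+3\,\tau(L^2)\le4.
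\end{equation}
\end{proposition}

\proof
1. The hypothesis says that $T=D+iL$ has numerical radius at most one. The matrix (\ref{eq.ando}) is $\one+\sigma_1\otimes D-\sigma_2\otimes L+\sigma_3\otimes Z$. We apply to it the automorphism of $M_2(\C)$ which sends $(\sigma_1,\sigma_2,\sigma_3)$ to $(\sigma_3,-\sigma_1,-\sigma_2)$ and find
\begin{equation}
\left(\begin{array}{cc}\one+D&L+iZ\\L-iZ&\one-D\end{array}\right)\ge0.
\end{equation}
Thus $L$ is the real part of $N=(\one+D)^{1/2}C(\one-D)^{1/2}$ for a contraction $C$ in the algebra. The number $\tau((\mathrm{Re}\,N)^2)$ is a convex function of $C$, and in a finite von Neumann algebra every contraction is the mean of two unitaries. It is therefore enough to prove (\ref{eq.radius}) for $L=\mathrm{Re}\,N$ with $C$ unitary.

\noindent
2. Put $S=(\one-D^2)^{1/2}$, $D'=CDC^*$ and $S'=CSC^*$. Since $\tau(D')=\tau(D)$,
\begin{displaymath}
\tau(NN^*)=\tau((\one+D)(\one-D'))=1-\tau(DD').
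\end{displaymath}
With $G=S^{1/2}CS^{1/2}$ we have $|\tau(N^2)|=|\tau(G^2)|\le\tau(GG^*)=\tau(SS')$. Hence
\begin{equation}
\tau(L^2)=\tfrac12\tau(NN^*)+\tfrac12\mathrm{Re}\,\tau(N^2)\le\tfrac12\big(1-\tau(DD')+\tau(SS')\big).
\end{equation}

\noindent
3. Left multiplication by $D$ and right multiplication by $D'$ commute on $L^2(\tau)$. So there is a probability measure $\nu$ on $[0,\pi]^2$ with
\begin{displaymath}
\tau(f(D)g(D'))=\int f(\cos\alpha)\,g(\cos\beta)\,\mathrm{d}\nu(\alpha,\beta),
\end{displaymath}
and its two marginals are equal. The left side of (\ref{eq.radius}) is at most the integral of
\begin{displaymath}
\sqrt2(\cos\alpha+\cos\beta)+\tfrac12(\cos^2\alpha+\cos^2\beta)+\tfrac32\big(1-\cos(\alpha+\beta)\big).
\end{displaymath}
In terms of $s=\cos\frac{\alpha+\beta}2$ and $r=\cos\frac{\alpha-\beta}2$ this function is
\begin{displaymath}
2\sqrt2\,sr+s^2r^2+(1-s^2)(1-r^2)+3(1-s^2)=4-(\sqrt2\,s-r)^2-2s^2(1-r^2),
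\end{displaymath}
which is at most $4$.
\qed

\section{Random sums with small coefficients}\label{sec.limit}

For $-1<r<1$ we call \textit{$r$-biased signs} a family of independent random variables $\om_i\in\{\pm1\}$ with mean $r$, and we put
\begin{equation}
\xi^r_i:=(\om_i-r)/\sqrt{1-r^2}.
\end{equation}
A sum $\sum_i\xi_i^rx_i$ with small matrix coefficients need not be close to a Gaussian variable, as anticommuting $x_i$ show. What survives of the central limit theorem is that its law hardly depends on $r$. We see this by Lindeberg's replacement method, in the spirit of the invariance principle of \cite{MOO}.

\begin{lemma}\label{lemma.lindeberg}
There is a constant $C_r$ such that for selfadjoint $x_0,x_1,\dots,x_n$ in a tracial algebra and all real $t$,
\begin{equation}
\Big|\E\,\tau\big(e^{it(x_0+\sum_j\xi_j^rx_j)}\big)-\E\,\tau\big(e^{it(x_0+\sum_j\xi_j^0x_j)}\big)\Big|\le C_r|t|^3\sum_{j=1}^n\tau(|x_j|^3).
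\end{equation}
\end{lemma}

\proof
Let $g(s)=\tau(e^{it(Y+sx)})$ with $Y,x$ selfadjoint. By Duhamel's formula, $g'''(s)$ is $(it)^3$ times an average of terms $\tau(U_0xU_1xU_2xU_3)$ with unitary $U_k$. H\"older's inequality gives $|g'''|\le|t|^3\tau(|x|^3)$. The variables $\xi^r_j$ and $\xi^0_j$ have the same mean and variance. By Taylor's formula, replacing one by the other changes the expectation by at most $\frac16(\E|\xi_j^r|^3+1)|t|^3\tau(|x_j|^3)$. We do this for $j=1,\dots,n$ in turn.
\qed

\begin{proposition}\label{prop.local}
For every $\eps>0$ there is $C(\eps)$ with the following property. Let $b_1,\dots,b_n$ be selfadjoint elements of a tracial algebra such that $\|\sum_i\om_ib_i\|_\infty\le1$ for all choices of signs, and let $D=\sum_ib_i$. Then
\begin{equation}\label{eq.local}
2\sqrt2\,\tau(D)+\tau(D^2)+3\sum_i\tau(b_i^2)\le4+\eps+C(\eps)\sum_i\tau(|b_i|^3).
\end{equation}
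\end{proposition}

\proof
We regard $L=\sum_i\xi_i^0b_i$ as an observable in the algebra of random operators, with the trace $\E\tau$. Its second moment is $\sum_i\tau(b_i^2)$, so the left side of (\ref{eq.local}) is at most $7$. If the statement is false, there is thus a sequence of families for which the left side exceeds $4+\eps$ while $\sum_i\tau(|b_i|^3)\to0$. Let $D_\infty,L_\infty$ be the elements of the tracial ultraproduct defined by the corresponding $D$ and $L$.

For $r$-biased signs we have
\begin{displaymath}
rD+\sqrt{1-r^2}\,\sum_i\xi_i^rb_i=\sum_i\om_ib_i,
\end{displaymath}
and the law of this random operator is supported in $[-1,1]$. By Lemma \ref{lemma.lindeberg}, the limit of these laws along the ultrafilter has the same characteristic function as $rD_\infty+\sqrt{1-r^2}L_\infty$. The trace of the ultraproduct is faithful, so this operator is a contraction for every $r\in(-1,1)$. By continuity and a change of sign the pair $(D_\infty,L_\infty)$ satisfies the hypothesis of Proposition \ref{prop.radius}. But it violates (\ref{eq.radius}).
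\qed

\noindent
If the $b_i$ are projections with sum $\one$, the left side of (\ref{eq.local}) is $4+2\sqrt2$. The ratio of this number to $4$ is $1+1/\sqrt2$.

\medskip

For two parties we need a similar result without a trace. Let $\rho$ be an invertible density matrix, with eigenvalues $\rho_j$ and eigenvectors $e_j$. On selfadjoint matrices we define
\begin{equation}\label{eq.kms}
\br X,Y\ke:=\Tr(\rho^{1/2}X\rho^{1/2}Y)=\br\psi,X\otimes Y^T\psi\ke,\qquad\psi=\sum_j\sqrt{\rho_j}\,e_j\otimes e_j,
\end{equation}
and $\|X\|^2:=\br X,X\ke$. The inner product of two positive matrices is non-negative, and one has
\begin{equation}\label{eq.kms.prop}
\|X\|^2\le\Tr(\rho X^2),\qquad|\br X,Y\ke|\le\|X\|_\infty\,\br\one,|Y|\ke.
\end{equation}
By the Schmidt decomposition every point of $\Q$ is of the form
\begin{equation}\label{eq.schmidt}
a_x=\br A_x,\one\ke,\qquad b_y=\br B_y,\one\ke,\qquad c_{xy}=\br A_x,B_y\ke
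\end{equation}
for some $\rho$ and observables $A_x,B_y$ acting on the same space. For $p\in\{1,2\}$ we put
\begin{equation}
F_p(X):=\Tr\Big[\big(\rho^{\frac1{2p}}X\rho^{\frac1{2p}}\big)_+^p\Big],
\end{equation}
where the subscript denotes the positive part. Then $F_1(X)$ is the maximum of $\br R,X\ke$ over $0\le R\le\one$, and $F_2(X)^{1/2}$ is its maximum over $R\ge0$ with $\|R\|\le1$. In particular $F_p^{1/p}$ is $1$-Lipschitz for the norm $\|\cdot\|$.

\begin{lemma}\label{lemma.invariance}
For every $r$ and $\eps>0$ there is $\delta>0$, independent of $\rho$ and of the dimension, such that the following holds. If $l_i$ are selfadjoint matrices with $\sum_il_i^2\le\one$ and $\|l_i\|_\infty\le\delta$, then for $|c|\le1$ and $p\in\{1,2\}$
\begin{equation}\label{eq.invariance}
\Big|\E F_p\Big(c\one+\sum_i\xi_i^rl_i\Big)-\E F_p\Big(c\one+\sum_i\xi_i^0l_i\Big)\Big|\le\eps.
\end{equation}
\end{lemma}

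\proof
1. Consider selfadjoint elements of a tracial algebra with $\|x_0\|_\infty\le1$, $\sum_{i\ge1}x_i^2\le\one$ and $\|x_i\|_\infty\le\delta$ for $i\ge1$. Let $\Delta(\delta)$ be the supremum of
\begin{displaymath}
\Big|\E\,\tau\Big[\Big(x_0+\sum_i\xi_i^rx_i\Big)_+^p\Big]-\E\,\tau\Big[\Big(x_0+\sum_i\xi_i^0x_i\Big)_+^p\Big]\Big|
\end{displaymath}
over all such families. We claim that $\Delta(\delta)\to0$ as $\delta\to0$. From $\tau(x_ix_jx_ix_j)\le\tau(x_i^2x_j^2)$ we get $\E\,\tau((\sum_i\xi^r_ix_i)^4)\le\max(3,\E(\xi_1^r)^4)$. So the laws concerned are tight, and $t_+^p$ is uniformly integrable for them. Along any sequence of families with $\delta\to0$ we may assume that both laws converge. As $\sum_i\tau(|x_i|^3)\le\delta$, the two limits coincide by Lemma \ref{lemma.lindeberg}, which proves the claim.

\noindent
2. Cut the real line into intervals of length $W$, with a uniformly random offset. Let $P_\alpha$ be the corresponding non-zero spectral projections of $\log\rho$, and put $l'_i=\sum_\alpha P_\alpha l_iP_\alpha$. The $l'_i$ satisfy the same bounds as the $l_i$. Two eigenvalues are separated with probability at most $|\log(\rho_j/\rho_k)|/W$, and $\sqrt{\rho_j\rho_k}\,|\log(\rho_j/\rho_k)|\le\rho_j+\rho_k$. Hence for some offset
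\begin{displaymath}
\sum_i\|l_i-l'_i\|^2\le\frac1W\sum_{i,j,k}(\rho_j+\rho_k)|(l_i)_{jk}|^2\le\frac2W.
\end{displaymath}
The arguments of $F_p$ in (\ref{eq.invariance}) have mean square norm at most $2$. By the Lipschitz property, replacing $l_i$ by $l_i'$ changes each of the two expectations by at most $4/\sqrt W$.

\noindent
3. Write $\rho P_\alpha=t_\alpha\rho_\alpha$ with $e^{-W}P_\alpha\le\rho_\alpha\le P_\alpha$. On the range of $P_\alpha$, with its normalised trace, step 1 applies to
\begin{displaymath}
x_0=c\,\rho_\alpha^{\frac1p},\qquad x_i=\rho_\alpha^{\frac1{2p}}\,l'_i\,\rho_\alpha^{\frac1{2p}}.
\end{displaymath}
This block enters $F_p$ with the weight $t_\alpha\Tr P_\alpha$, and the sum of these weights is at most $e^W$. Altogether the left side of (\ref{eq.invariance}) is at most $8/\sqrt W+e^W\Delta(\delta)$. We choose first $W$ and then $\delta$.
\qed

\section{The subspace of consistent answers}\label{sec.subspace}

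The \textit{quantum value} $\val(G)$ of a two-player game $G$ is the supremum of the winning probabilities of finite dimensional entangled strategies. We use two known theorems.

\begin{theorem}\label{th.mip}{\rm\cite{JNVWY}}
From a Turing machine one can compute a finite game $G$ with a rational distribution of question pairs $(x,y)$, such that:

\noindent
1) if the machine halts, then there are projective measurements $(P^x_a)$ and $(Q^y_b)$ in a matrix algebra such that, for each question pair of positive probability, $P^x_a$ commutes with $Q^y_b$, and $P^x_aQ^y_b=0$ whenever $(a,b)$ is rejected;

\noindent
2) if the machine does not halt, then $\val(G)\le\frac12$.
\end{theorem}

\noindent
The measurements in 1) form the ``projective, consistent and commuting'' perfect strategy of \cite[Section 12]{JNVWY}, restricted to the support of its state.

\begin{theorem}\label{th.dsv}{\rm\cite{DSV}}
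Let $G$ be a projection game, that is, one in which the questions and the answer of the first player leave at most one correct answer to the second. If $\val(G)\le1-\eps$, then the $k$-fold parallel repetition satisfies $\val(G^{\otimes k})\le(1-C\eps^c)^{k/2}$, with universal constants $c,C>0$.
\end{theorem}

\begin{definition}{\rm
A \textit{labelled subspace} consists of a finite set $V$ with a strictly positive rational probability distribution, non-empty finite sets $I_v$ for $v\in V$, and a rational subspace $\h$ of $\bigoplus_v\R^{I_v}$. We denote by $\Pi$ the orthogonal projection onto $\h$ for the inner product $\E_v\sum_is_{v,i}s'_{v,i}$.}
\end{definition}

\noindent
The real matrix $\Pi$ also acts on families $s=(s_{v,i})$ of selfadjoint matrices. For every $\rho$ it is an orthogonal projection with respect to
\begin{equation}
\br s,s'\ke:=\E_v\sum_{i\in I_v}\br s_{v,i},s'_{v,i}\ke,
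\end{equation}
the inner product on the right being (\ref{eq.kms}). We call a family $y$ a \textit{sub-measurement} if $y_{v,i}\ge0$ and $\sum_iy_{v,i}\le\one$ for all $v$.

\begin{definition}{\rm
A labelled subspace is \textit{perfect} if there are projections $P_{v,i}$ in a matrix algebra with $\sum_iP_{v,i}=\one$ for all $v$ and $\Pi P=P$. It is \textit{$\eta$-diffuse} if $\|\Pi y\|\le\eta$ for every $\rho$ and every sub-measurement $y$.}
\end{definition}

\begin{theorem}\label{th.subspace}
For every $\eta>0$ there is an algorithm which associates to a Turing machine a labelled subspace. The subspace is perfect if the machine halts and $\eta$-diffuse otherwise.
\end{theorem}

\proof
The proof has four steps.

\noindent
1. Passage to a projection game.

\noindent
Let $G$ be the game of Theorem \ref{th.mip}. We may assume that every question pair has an accepted pair of answers. Otherwise the machine does not halt, and we replace $G$ by the game in which one player must guess a random bit given to the other.

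In the usual oracularisation $G_1$, the first player receives $v=(x,y)$ and replies with an element $i=(a,b)$ of the set $I_v$ of accepted pairs. The second player receives $u$, which is $x$ or $y$ with equal probability, and is told which. They win if his reply is the corresponding component $\pi_{vu}(i)$.

Take a strategy for $G_1$, which we may assume projective, with state $\psi$, measurements $R^{xy}_{ab}$ for the first player and $S^x_a,S^y_b$ for the second. Let $\eps_1,\eps_2$ be its failure probabilities in the two cases. With $R^{xy}_a=\sum_bR^{xy}_{ab}$ we have $\E\sum_a\|(R^{xy}_a-S^x_a)\psi\|^2=2\eps_1$. If $y'$ is an independent copy of $y$ given $x$, it follows that
\begin{displaymath}
\E\sum_a\|(R^{xy'}_a-R^{xy}_a)\psi\|^2\le8\eps_1.
\end{displaymath}
The measurements $R^{xy}_a$ and $S^y_b$ give a rejected pair with probability at most $\eps_2$. The measurements $R^{xy'}_a$ and $S^y_b$ form a strategy for $G$. By the triangle inequality it loses with probability at most $(\sqrt{\eps_2}+\sqrt{8\eps_1})^2\le9(\eps_1+\eps_2)$. Thus $\val(G_1)\le\frac{35}{36}$ if the machine does not halt. By Theorem \ref{th.dsv} we can fix $k$, depending only on $\eta$, such that in this case
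\begin{equation}\label{eq.repeated}
\val(G_1^{\otimes k})\le\eta^2/8.
\end{equation}

\noindent
2. Definition of the subspace.

\noindent
Let $d$ be the largest number of answers of the first player in $G_1$, and choose $N\ge k$ with $k^2d^k/N\le\eta^2/8$. From now on $v=(v_1,\dots,v_N)$ is a tuple of independent questions of the first player, $V$ is the set of such tuples of positive probability, and $I_v=\prod_mI_{v_m}$. Given $v$, choose a uniform $k$-element subset $T$ of $\{1,\dots,N\}$, draw $u_m$ given $v_m$ independently for $m\in T$, and put
\begin{displaymath}
u=\big(T,(u_m)_{m\in T},(v_m)_{m\notin T}\big).
\end{displaymath}
The map $\pi_{vu}$ on $I_v$ applies $\pi_{v_mu_m}$ to the coordinates in $T$ and keeps the others. Its fibres have at most $d^k$ elements. We write $(\pi_{vu}s_v)_j$ for the sum of the $s_{v,i}$ with $\pi_{vu}(i)=j$. The space $\h$ consists of those $s$ for which $\pi_{vu}s_v$ depends only on $u$.

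If the machine halts, we attach to $v_m=(x,y)$ and $i_m=(a,b)$ the projection $P^x_aQ^y_b$, and let $P_{v,i}$ be the tensor product over $m$. Summing over $b$ or over $a$ leaves $P^x_a$ or $Q^y_b$. Hence the subspace is perfect.

\noindent
3. Reduction to two norms.

\noindent
Suppose that the machine does not halt. Let $y$ be a sub-measurement and $s=\Pi y$. For $i\ne i'$ let $K_v(i,i')$ be the probability, given $v$, that $\pi_{vu}(i)=\pi_{vu}(i')$, and put $K_v(i,i)=0$. Define
\begin{displaymath}
Y_u=\E\,[\pi_{vu}y_v\mid u],\qquad z_{v,i}=\E\,[Y_{u,\pi_{vu}(i)}\mid v].
\end{displaymath}
The $Y_{u,j}$ are positive and $\sum_jY_{u,j}\le\one$. Since $\pi_{vu}s_v$ depends only on $u$,
\begin{displaymath}
\br y+Ky,s\ke=\E_{v,u}\sum_j\br(\pi_{vu}y_v)_j,(\pi_{vu}s_v)_j\ke=\E_{v,u}\sum_j\br Y_{u,j},(\pi_{vu}s_v)_j\ke=\br z,s\ke.
\end{displaymath}
As $\br y,s\ke=\|s\|^2$, this gives $\|s\|\le\|Ky\|+\|z\|$.

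\noindent
4. The estimates.

\noindent
Two different labels differ in some coordinate, and they are identified only if that coordinate lies in $T$. So the entries of the symmetric matrix $K_v$ are at most $k/N$. Its row sums are at most $d^k$, hence the entries of $K_v^2$ are at most $kd^k/N$. The numbers $\br y_{v,i},y_{v,i'}\ke$ are non-negative with sum at most $1$. Therefore $\|Ky\|^2\le kd^k/N\le\eta^2/4$.

Next let $u,u'$ be independent given $v$, with subsets $T,T'$. Then
\begin{equation}\label{eq.z}
\|z\|^2=\E\sum_{i\in I_v}\br Y_{u,\pi_{vu}(i)},Y_{u',\pi_{vu'}(i)}\ke.
\end{equation}
Complete each $Y_u$ to a measurement, which can only increase the right side. By (\ref{eq.kms}) the number $\br Y_{u,j},Y_{u',j'}\ke$ is then the probability that two players who share $\psi$ obtain $j$ and $j'$. Each pair $(j,j')$ occurs at most $d^k$ times in the sum, and $T$ meets $T'$ with probability at most $k^2/N$. This event contributes at most $\eta^2/8$.

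If $T$ and $T'$ are disjoint, each pair $(j,j')$ occurs at most once, and only if $j_m=\pi_{v_mu_m}(j'_m)$ for all $m\in T$. Fix $T$, $T'$ and all questions outside $T$. Then $u'$ is a function of $(v_m)_{m\in T}$ and $u$ is a function of $(u_m)_{m\in T}$, so the two measurements are a strategy for $G_1^{\otimes k}$. By (\ref{eq.repeated}) this case also contributes at most $\eta^2/8$ to (\ref{eq.z}). We conclude that $\|z\|\le\eta/2$ and $\|s\|\le\eta$.
\qed

\noindent
A diffuse subspace sees only the small part of a family, in the following sense.

\begin{lemma}\label{lemma.split}
For all $\eps,\delta\in(0,1)$ there is $\eta>0$ with this property. If $\h$ is $\eta$-diffuse and $s$ satisfies $\sum_is_{v,i}^2\le\one$ for all $v$, then there is a family $l$ with $\sum_il_{v,i}^2\le\one$, $\|l_{v,i}\|_\infty\le\delta$ and
\begin{equation}
\|\Pi s\|^2\le2\br s,l\ke-\|l\|^2+\eps.
\end{equation}
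\end{lemma}

\proof
Let $\zeta=\eps/12$, $J=\lceil\zeta^{-2}\rceil$, $\theta_j=\delta\zeta^j$ and $\eta=\zeta\theta_J/2$. For $0\le j<J$ we split every $s_{v,i}$ by functional calculus as $s=h+m+l$. The three terms are the parts on which $|s|$ is above $\theta_j$, in $(\theta_{j+1},\theta_j]$, and at most $\theta_{j+1}$. The intervals are disjoint, so for some $j$ we have $\E_v\sum_i\Tr(\rho\,m_{v,i}^2)\le\zeta^2$, and then $\|m\|\le\zeta$.

From $\theta_j|h|\le s^2$ we see that $\theta_jh_+$ and $\theta_jh_-$ are sub-measurements. Thus $\|\Pi h\|\le2\eta/\theta_j\le\zeta$. By (\ref{eq.kms.prop}) we also have $|\br h,l\ke|\le\theta_{j+1}/\theta_j=\zeta$ and $\|l\|\le1$. It follows that
\begin{displaymath}
\|\Pi s\|^2\le(\|l\|+2\zeta)^2\le\|l\|^2+8\zeta,\qquad2\br s,l\ke-\|l\|^2\ge\|l\|^2-4\zeta.
\end{displaymath}
\qed

\section{The threshold of undecidability}\label{sec.threshold}

We begin with the tracial case. Here linear relations between the observables can be imposed by a penalty term, as is done for classical quadratic programmes in \cite{ABHKS}.

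\begin{lemma}\label{lemma.penalty}
Let $E\subset\R^N$ be a rational subspace and let
\begin{displaymath}
q(Y)=\sum_k\beta_k\,\tau(Y_k)+\sum_{k,l}\kappa_{kl}\,\tau(Y_kY_l)
\end{displaymath}
have rational coefficients. Let $m$ be the supremum of $q$ over all tuples of observables $Y\in E\otimes M$ in finite dimensional tracial algebras $M$. From these data and a rational $\eps>0$ one can compute $n$ and a rational tracial functional $\Phi$ with $|\Phi[\D_n]-m|\le\eps$.
\end{lemma}

\proof
Let $|q|$ be the sum of the moduli of the coefficients, and fix a rational $\theta>0$ with $8\theta|q|\le\eps/2$. Let $R$ be the component of $Y$ in $E^\perp\otimes M$ and put
\begin{displaymath}
q'(Y)=q(Y)-|q|\,\theta^{-4}\sum_k\tau(R_k^2).
\end{displaymath}
The supremum $m'$ of $q'$ over all finite dimensional tuples of observables satisfies $m'\ge m\ge0$. We may assume $|q|>0$. If $q'(Y)\ge0$ then $\sum_k\tau(R_k^2)\le\theta^4$. The spectral projection $e$ of $\sum_kR_k^2$ for $[0,\theta^2]$ therefore has $\tau(\one-e)\le\theta^2$, and $\|R_ke\|_\infty\le\theta$. The operators
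\begin{displaymath}
Y'_k=(1+\theta)^{-1}e(Y_k-R_k)e
\end{displaymath}
are observables, they form an element of $E\otimes M$, and $Y_k'$ is within $4\theta$ of $Y_k$ in $L^2(\tau)$. Hence $q'(Y)\le q(Y')+8\theta|q|$, and $m'\le m+\eps/2$.

It remains to remove the squares. Substitute $Y_k=\frac1t\sum_{j=1}^tS_{kj}$ in $q'$ and delete the terms $\tau(S_{kj}^2)$. The result is a tracial functional $\Phi$ in $n=Nt$ variables, which differs from $q'(Y)$ by at most $|q'|/t$ on observables. Every tuple $Y$ of observables is obtained in this way, by taking $S_{kj}=Y_k$. By Remark 2) in Section \ref{sec.rounding} we get $|\Phi[\D_n]-m'|\le|q'|/t$, and we choose $t$ large.
\qed

\begin{proposition}\label{prop.tracial}
For every $\eps>0$ one can compute from a Turing machine a rational tracial functional with $\Phi[\D_n]\ge4+2\sqrt2-\eps$ if the machine halts, and $\Phi[\D_n]\le4+\eps$ otherwise.
\end{proposition}

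\proof
Take the labelled subspace of Theorem \ref{th.subspace}. We use one variable $Y_{v,\om}$ for each $v\in V$ and $\om\in\{\pm1\}^{I_v}$, and let $E$ be the image of $\h$ under the injective map
\begin{displaymath}
b\mapsto Y,\qquad Y_{v,\om}=\sum_i\om_ib_{v,i}.
\end{displaymath}
With $D_v=\sum_ib_{v,i}$ we define on $E\otimes M$
\begin{equation}
q(Y)=\E_v\Big[2\sqrt2\,\tau(D_v)+\tau(D_v^2)+3\sum_i\tau(b_{v,i}^2)\Big].
\end{equation}
If the subspace is perfect then $b=P$ gives symmetries $Y_{v,\om}$ with $q(Y)=4+2\sqrt2$.

Suppose that it is $\eta$-diffuse and that the $Y_{v,\om}$ are observables. We realise $M$ as an algebra of matrices and take for $\rho$ the density of $\tau$, which is central in $M$. Then (\ref{eq.kms}) is $\tau(XY)$. Averaging $Y_{v,\om}^2$ over $\om$ shows that $\sum_ib_{v,i}^2\le\one$. So $\|b\|\le1$, and $b_+^2$ and $b_-^2$ are sub-measurements. Since $b=\Pi b$,
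\begin{displaymath}
\E_v\sum_i\tau(|b_{v,i}|^3)=\br\Pi(b_+^2-b_-^2),b\ke\le2\eta.
\end{displaymath}
By Proposition \ref{prop.local} we get $q(Y)\le4+\eps/4+2\eta\,C(\eps/4)$, which is at most $4+\eps/2$ for suitable $\eta$. Finally we replace the coefficient $2\sqrt2$ by a rational number within $\eps/4$ of it, and apply Lemma \ref{lemma.penalty} with a precision at most $\eps/4$.
\qed

A Bell functional is bilinear in the observables of the two parties and allows no such penalty. Following \cite{BRS} we put the projection $\Pi$ itself into the functional. The negative multiple of the identity in (\ref{eq.two}) below is the device used by A.~M.~Davie and J.~A.~Reeds to bound Grothendieck's constant from below \cite{DR}.

\begin{proposition}\label{prop.bell}
For every $\eps>0$ one can compute from a Turing machine rational Bell functionals $\Phi$ and $\Psi$, the second one-sided, with the following values. If the machine halts then $\Phi[\Q]\ge1$ and $\Psi[\Q]\ge\frac54$. Otherwise $\Phi[\Q]\le\frac34+3\eps$ and $\Psi[\Q]\le1+3\eps$.
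\end{proposition}

\proof
Let $\eps<1$. Choose $\delta<1$ by Lemma \ref{lemma.invariance} for $r\in\{\frac12,\frac35\}$, then $\eta$ by Lemma \ref{lemma.split}, and take the labelled subspace of Theorem \ref{th.subspace}. The questions of both parties are the pairs $(v,\om)$ with $\om\in\{\pm1\}^{I_v}$. We write the observables as $A_v(\om)$, $B_v(\om)$ and use the form (\ref{eq.schmidt}). Each party is assigned a bias $r$, and expectations are over $v$ and $r$-biased signs. The coefficients
\begin{displaymath}
\hat A_{v,i}=\E_\om\,\xi_i^rA_v(\om)
\end{displaymath}
satisfy $\sum_i\hat A_{v,i}^2\le\E_\om A_v(\om)^2\le\one$ by Bessel's inequality, and likewise for $B$. We apply Lemma \ref{lemma.split} to $s=\frac12(\hat A+\hat B)$. If the machine does not halt this gives
\begin{equation}\label{eq.light}
\br\hat A,\Pi\hat B\ke\le\|\Pi s\|^2\le\br\hat A+\hat B,l\ke-\|l\|^2+\eps.
\end{equation}
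We put $L^r=\sum_i\xi_i^rl_{v,i}$, so that $\E\|L^r\|^2=\|l\|^2$ for every $r$. If the machine halts we use the maximally mixed $\rho$ and $A_v(\om)=B_v(\om)=\sum_i\om_iP_{v,i}$. At bias $r$ this function has mean $r\one$ and coefficients $\sqrt{1-r^2}\,P$, where $\|P\|=1$.

\medskip\noindent
1. Give both parties the bias $r=\frac12$ and define
\begin{equation}\label{eq.two}
\Phi=\tfrac12\,\E\br A+B,\one\ke+\br\hat A,\Pi\hat B\ke-\tfrac14\,\E\br A_v(\om),B_v(\om)\ke.
\end{equation}
This is a rational linear form in the correlation. In the halting case it takes the value $\frac12+\frac34-\frac14=1$.

In the other case put $S=\frac12(A+B)$ and $R=\one-S\ge0$. We have $\br A,B\ke\ge2\|S\|^2-1$ and $\br S,\one\ke-\frac12\|S\|^2=\frac12-\frac12\|R\|^2$. As $L^r$ has mean zero, $\br\hat A+\hat B,l\ke=-2\,\E\br R,L^r\ke$. With (\ref{eq.light}) we obtain
\begin{eqnarray*}
\Phi&\le&\tfrac34+\E\Big[2\br R,-L^r\ke-\tfrac12\|R\|^2\Big]-\|l\|^2+\eps\\
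&\le&\tfrac34+2\,\E F_2(-L^r)-\|l\|^2+\eps,
\end{eqnarray*}
because $\br R,-L^r\ke\le\|R\|F_2(-L^r)^{1/2}$. Lemma \ref{lemma.invariance} allows us to replace $L^r$ by $L^0$ at a cost of $2\eps$. The law of $L^0$ is symmetric and $F_2(X)+F_2(-X)=\|X\|^2$, so $2\,\E F_2(-L^0)=\|l\|^2$. Thus $\Phi\le\frac34+3\eps$.

\medskip\noindent
2. Give the first party the bias $0$ and the second the bias $r=\frac35$, and define
\begin{equation}
\Psi=\tfrac34\,\E\br B,\one\ke+\br\hat A,\Pi\hat B\ke.
\end{equation}
In the halting case the value is $\frac9{20}+\frac45=\frac54$. In the other case (\ref{eq.light}) gives
\begin{displaymath}
\Psi\le\E\br A,L^0\ke+\E\br B,\tfrac34\one+L^r\ke-\|l\|^2+\eps.
\end{displaymath}
The maximum of $\br B,X\ke$ over observables $B$ is $F_1(X)+F_1(-X)$. By Lemma \ref{lemma.invariance} the second term is therefore at most $\E\br B',\frac34\one+L^0\ke+2\eps$, where $B'_v(\om)$ is a maximising observable and the signs are now unbiased.

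Let $m=\E\br B',\one\ke$, and let $A^o$, $B^o$ be the odd parts of $A$, $B'$ under $\om\mapsto-\om$. Since $L^0$ is odd,
\begin{displaymath}
\Psi\le\tfrac34m+\E\Big[\br A^o+B^o,L^0\ke-\|L^0\|^2\Big]+3\eps\le\tfrac34m+\tfrac14\,\E\|A^o+B^o\|^2+3\eps.
\end{displaymath}
For any odd function $X$ whose values are observables, (\ref{eq.kms.prop}) gives
\begin{displaymath}
\E\br X,B^o\ke=\E\br-X,\one-B'\ke\le\E\br\one,\one-B'\ke=1-m.
\end{displaymath}
Taking $X=A^o$ and $X=B^o$ we get $\E\|A^o+B^o\|^2\le1+3(1-m)$. Hence $\Psi\le1+3\eps$.
\qed

We say that an algorithm \textit{approximates} a quantity $w\ge0$ \textit{within the factor} $\lambda\ge1$ if it always returns a rational number between $w/\lambda$ and $w$. The preceding results combine into our main theorem.

\begin{theorem}\label{th.main}
1) For rational tracial functionals, $\Phi[\D_n]$ can be approximated in polynomial time within every factor $\lambda>1+1/\sqrt2$. No algorithm, whatever its running time, approximates it within a factor $\lambda<1+1/\sqrt2$.

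\noindent
2) For rational Bell functionals, $\Phi[\Q]$ can be approximated in polynomial time within every $\lambda>3/2$, and by no algorithm within any $\lambda<4/3$.

\noindent
3) For one-sided Bell functionals the same holds with $\sqrt2$ and $5/4$.
\end{theorem}

\proof
The algorithms solve the semidefinite programme and divide by the constant of Theorem \ref{th.rounding}. An approximation within a factor below $(4+2\sqrt2)/4$, $4/3$ or $5/4$ would distinguish the two cases of Proposition \ref{prop.tracial} or \ref{prop.bell} for small $\eps$, and so decide the halting problem.
\qed

\noindent
It is known from \cite{Ru,JNVWY} that $\D_n$ is not dense in $\D_n^c$ for large $n$. We can now say by how much.

\begin{corollary}\label{cor.connes}
The least $\lambda$ such that $\D_n^c\subset\lambda\,\overline{\D_n}$ for all $n$ is $1+1/\sqrt2$. The least $\lambda$ such that $\Q^c\subset\lambda\,\overline{\Q}$ for all finite question sets lies in $[4/3,3/2]$.
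\end{corollary}

\proof
The upper bounds follow from Theorem \ref{th.rounding}. For the lower bounds we argue as in \cite{JNVWY}.

The points of $\D_n^c$ are given by the normalised positive definite functions $\phi$ on the free product of $n$ groups of order two which satisfy $\phi(gh)=\phi(hg)$. Imposing the two conditions only for words $g,h$ of bounded length gives a sequence of semidefinite programmes. By compactness their values decrease to $\Phi[\D^c_n]$. So an inequality $\Phi[\D_n^c]<t$ with rational $t$ can be verified in finite time whenever it is true.

Suppose that the inclusion holds with $\lambda<1+1/\sqrt2$. Choose $\eps>0$ and a rational $t$ with $\lambda(4+\eps)<t<4+2\sqrt2-\eps$. The functional of Proposition \ref{prop.tracial} then satisfies $\Phi[\D_n^c]<t$ exactly when the machine does not halt. Running the machine in parallel with the verification decides the halting problem, which is impossible. The second assertion follows in the same way from Proposition \ref{prop.bell}, since $\Phi[\Q^c]$ is the decreasing limit of the values of a computable sequence of semidefinite programmes \cite{NPA}.
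\qed

\section{An example: tilted XOR games}

In a \textit{tilted XOR game} $G$ \cite{CCT} the players receive random questions $(x,y)$ and reply with signs. They win if the product of the replies equals a prescribed sign $f(x,y)$. There is one exceptional question $x=\perp$, for which the reply of the second player alone must equal $f(\perp,y)$. The winning probability is $\frac12+\frac12\Phi_G$, where the \textit{bias} $\Phi_G$ is a one-sided Bell functional. Up to a positive factor every non-zero one-sided functional is of this form. By Theorem \ref{th.main} the threshold for approximating the quantum bias thus lies between $5/4$ and $\sqrt2$.

For games with value close to one a better estimate is available. Let $w(G)$ be the maximum of $\frac12+\frac12\Phi_G$ over the points of $\V$ which satisfy
\begin{equation}\label{eq.positivity}
|a_x-b_y|\le1-c_{xy},\qquad|a_x+b_y|\le1+c_{xy}.
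\end{equation}
These inequalities say that the four outcome probabilities are non-negative. So $w(G)$ is the value of a semidefinite programme and is at least $\val(G)$. The next result is a counterpart, with marginals, of the linear bound for unique games in \cite{KRT}.

\begin{proposition}
Every tilted XOR game satisfies $w(G)^2\le\val(G)\le w(G)$.
\end{proposition}

\proof
The players share a maximally entangled state and a number $t$ uniform in $[0,1]$, of which only finitely many ranges matter. The first player replies with the sign of $a_x$ if $|a_x|>t$, and otherwise measures $\gamma(u_x)$. The second does the same with $b_y$ and $\gamma(v_y)^T$. The marginals are reproduced exactly.

Consider a question pair with $x\ne\perp$. After changing the sign of $v_y$ if necessary, we may assume $f(x,y)=1$, and we drop the indices. Put $m=\max(|a|,|b|)$ and $z=-\mathrm{sign}(ab)\min(|a|,|b|)$. The expected product of the replies is $c'=-z+(1-m)c$. We have $m-z\ge0$, and $m+z=|a-b|\le1-c$ by (\ref{eq.positivity}). Therefore
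\begin{displaymath}
c-c'=\frac{1+c}2(m+z)-\frac{1-c}2(m-z)\le\frac{1-c^2}2,
\end{displaymath}
which is the same as $\frac{1+c'}2\ge\big(\frac{1+c}2\big)^2$. On every question pair the winning probability is thus at least the square of the one assigned by the programme. We conclude by Jensen's inequality.
\qed

\begin{corollary}
Let $\frac12\le s<c\le1$ be constants with
\begin{equation}
s<\max\Big\{c^2,\ \frac12+\frac{c-1/2}{\sqrt2}\Big\}.
\end{equation}
Then tilted XOR games with $\val(G)\ge c$ can be distinguished in polynomial time from those with $\val(G)<s$.
\end{corollary}

\proof
In the first case $w(G)\ge c$. In the second case the proposition and part 2) of Theorem \ref{th.rounding} bound $w(G)$ by a constant smaller than $c$.
\qed

\noindent
For $c=0.75$ and $c=0.99$ this allows $s=0.676$ and $s=0.98$. The polynomial time region of \cite{CCT} ends at about $0.659$ and $0.936$.

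\medskip\noindent
\textbf{Remark.} Our reductions are computable, but we make no claim on their running time, and the normalised bias of the games which they produce may be very small. They give no new fixed pair $(c,s)$ for which the problem is undecidable, and in this respect they do not contain the theorem of \cite{CCT}. The exact thresholds in parts 2) and 3) of Theorem \ref{th.main} remain open.

\begin{thebibliography}{99}

\bibitem{An} T.~Ando, Structure of operators with numerical radius one, \textit{Acta Sci. Math. (Szeged)} \textbf{34} (1973), 11--15.

\bibitem{ABHKS} S.~Arora, E.~Berger, E.~Hazan, G.~Kindler, M.~Safra, On non-approximability for quadratic programs, \textit{Proc. FOCS} (2005).

\bibitem{Be} S.~Beigi, A lower bound on the value of entangled binary games, \textit{Quantum Inf. Comput.} \textbf{10} (2010).

\bibitem{BRS} J.~Bri\"et, O.~Regev, R.~Saket, Tight hardness of the non-commutative Grothendieck problem, \textit{Theory Comput.} \textbf{13} (2017).

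\bibitem{CCT} R.~Cleve, E.~Culf, A.~Taller, XOR games at full tilt: the hardness of binary nonlocal games, arXiv:2607.06876 (2026).

\bibitem{CHTW} R.~Cleve, P.~H\o yer, B.~Toner, J.~Watrous, Consequences and limits of nonlocal strategies, \textit{Proc. CCC} (2004).

\bibitem{CMS} E.~Culf, H.~Mousavi, T.~Spirig, Approximation algorithms for noncommutative CSPs, \textit{Proc. FOCS} (2024).

\bibitem{DR} A.~M.~Davie, Lower bound for $K_G$, unpublished note (1984); J.~A.~Reeds, A new lower bound on the real Grothendieck constant, unpublished note (1991).

\bibitem{DSV} I.~Dinur, D.~Steurer, T.~Vidick, A parallel repetition theorem for entangled projection games, \textit{Comput. Complexity} \textbf{24} (2015), 201--254.

\bibitem{GRSW} V.~Guruswami, P.~Raghavendra, R.~Saket, Y.~Wu, Bypassing UGC from some optimal geometric inapproximability results, \textit{ACM Trans. Algorithms} \textbf{12} (2016).

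\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, H.~Yuen, $\mathrm{MIP}^*=\mathrm{RE}$, arXiv:2001.04383 (2020).

\bibitem{KRT} J.~Kempe, O.~Regev, B.~Toner, Unique games with entangled provers are easy, \textit{SIAM J. Comput.} \textbf{39} (2010), 3207--3229.

\bibitem{Kh} S.~Khot, Hardness results for coloring 3-colorable 3-uniform hypergraphs, \textit{Proc. FOCS} (2002).

\bibitem{MOO} E.~Mossel, R.~O'Donnell, K.~Oleszkiewicz, Noise stability of functions with low influences: invariance and optimality, \textit{Ann. of Math.} \textbf{171} (2010), 295--341.

\bibitem{MS} H.~Mousavi, T.~Spirig, A quantum unique games conjecture, \textit{Proc. ITCS} (2025).

\bibitem{NPA} M.~Navascu\'es, S.~Pironio, A.~Ac\'in, A convergent hierarchy of semidefinite programs characterizing the set of quantum correlations, \textit{New J. Phys.} \textbf{10} (2008), 073013.

\bibitem{Ru} T.~B.~Russell, Two-outcome synchronous correlation sets and Connes' embedding problem, \textit{Quantum Inf. Comput.} \textbf{20} (2020).

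\bibitem{Ts} B.~S.~Tsirelson, Quantum analogues of the Bell inequalities. The case of two spatially separated domains, \textit{J. Soviet Math.} \textbf{36} (1987), 557--570.

\end{thebibliography}

\end{document}
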